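# Local observables of sine–Gordon in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the massive sine–Gordon field on $\mathbb R^2$ and its local observables for every $\beta^2<8\pi$ and every real coupling. The observables include all monomials in the field and its derivatives, multiplied by vertex fields $e^{i\alpha\phi}$ of arbitrary complex charge. Their correlation functions are smooth away from the diagonal, and their products have an operator product expansion to any order. Wick ordering suffices for the vertex field when $|\mathrm{Re}\,\alpha|<4\pi/\beta$, and we prove that this strip cannot be widened. The large field problem is solved by combining Gaussian domination with a comparison principle that exchanges the two signs of the coupling.

**Contents.** 1 Introduction. 2 A priori bounds. 3 The flow equations. 4 The effective force. 5 Observables and their products. 6 Linear independence and the Wick threshold. 7 The operator product expansion. 8 Removing the cutoffs. A Heat kernel estimates.

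# 1 Introduction

This paper constructs the local fields of the massive sine–Gordon model throughout its superrenormalisable range. We use the framework of Gubinelli and Paulovics [13]. There the interacting field is the terminal value of a process indexed by scale, and an observable is a martingale in the filtration of that process. They treat three families of observables for $\beta^2<6\pi$. The restriction on $\beta$ reflects a large field problem: beyond $6\pi$, the perturbative bounds on the drift grow with the field.

Fix $m>0$, $\lambda\in\mathbb R$ and $0<\beta^2<8\pi$. Put $A=-\Delta+m^2$, $\delta=1-\beta^2/8\pi$ and
$$\dot G_t=t^{-2}e^{-A/t},\qquad G_{t,s}=\int_t^s\dot G_u\,du,\qquad G_t=G_{0,t}=A^{-1}e^{-A/t}.$$
Let $\mathbb P^0$ be the law of the centred Gaussian process $(\varphi_t)$ with covariance $G_{t\wedge s}$. Write ${:}\cdot{:}_t$ for Wick ordering with respect to $G_t$.

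A *volume cutoff* is a measurable $\rho:\mathbb R^2\to[0,1]$ of compact support. By $\rho\to1$ we mean that $\rho=1$ on discs about the origin whose radii tend to infinity. On paths up to time $T$ define
$$d\mathbb P_T^\rho\propto e^{-V_T(\varphi_T)}d\mathbb P^0,\qquad V_T(\phi)=\lambda\int\rho(y){:}\cos\beta\phi(y){:}_T\,dy .$$
The law $\nu_T^\rho$ of $\varphi_T$ is the regularised sine–Gordon measure of [13]. Let $\mathcal T_t$ denote the bounded continuous functions of finitely many of the fields $\varphi_u\in C^\infty(\mathbb R^2)$, $u\le t$.

A *core* is an expression
$$b(\phi;y)=\phi(y)^k\,e^{i\alpha\phi(y)}\prod_{j=1}^n\partial^{\mu_j}\phi(y),\qquad k,n\ge0,\quad\alpha\in\mathbb C,\quad\mu_j\neq0 .$$
Its *dimension*, in units of $t$, is $\kappa_b=\mathrm{Re}(\alpha^2)/8\pi+\frac12\sum_j|\mu_j|$.

**Theorem 1.1.** *Let $\beta^2<8\pi$, $m>0$ and $\lambda\in\mathbb R$. Every sequence $T\to\infty$, $\rho\to1$ has a subsequence along which $\nu_T^\rho$ converges weakly in $H^{-\varepsilon}(\langle x\rangle^{-n})$ for all $\varepsilon>0$, $n>2$. Each core $b$ has a renormalisation*
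$$O_T^b={:}b{:}_T+\sum_{b'}c_{bb'}(T)\,{:}b'{:}_T ,\tag{1.1}$$
*where $b'$ runs over a finite set of cores with $\kappa_{b'}\le\kappa_b-\delta$, and the numbers $c_{bb'}(T)$ do not depend on $\rho$ or $y$. Along any convergent subsequence, with limit $\nu$, the following hold.*

1. *The processes converge in finite-dimensional distributions to a Markov process $\varphi$ with $\mathrm{Law}(\varphi_\infty)=\nu$.*
2. *For each $b$ and $y$ there is a martingale $[\![b(y)]\!]$, with all moments finite at each time, such that*
$$\mathbb E_T^\rho[\Psi\,O_T^b(\varphi_T;y)]\to\mathbb E[\Psi\,[\![b(y)]\!]_t],\qquad\Psi\in\mathcal T_t .$$
*For all $p,M<\infty$ it has a germ $q$, given by finite-order perturbation theory, with $\|[\![b(y)]\!]_t-q_t(\varphi_t)\|_{L^p}\lesssim\langle t\rangle^{-M}$. The same holds for the derivatives $\partial_y^\mu O_T^b$.*
3. *If $b=\phi^ke^{i\alpha\phi}$ with $|\mathrm{Re}\,\alpha|<4\pi/\beta$, then $O_T^b={:}b{:}_T$.*
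4. *For fixed $y$, the martingales $[\![b(y)]\!]$ are linearly independent.*
5. *The process solves $d\varphi_t=-\dot G_tF_t\,dt+dB_t$, where $B$ is a Brownian martingale with covariance $G_t$ and $F(y)=-\beta\lambda[\![\sin\beta\phi(y)]\!]$. If $\lambda\ne0$, then $\nu$ is not Gaussian.*

Items 2 and 3 cover the observables $\phi^k$, $\partial^\mu\phi$ and $\partial^\mu e^{i\alpha\phi}$ of [13, Theorem 1.1]. In the next three theorems we fix a convergent subsequence.

**Theorem 1.2.** *For cores $b_1,\dots,b_n$ and distinct points $y_1,\dots,y_n$, item 2 holds for $\prod_jO_T^{b_j}(y_j)$, with a limiting martingale $\bigstar_j[\![b_j(y_j)]\!]$. For every partition $\mathcal P$ of $\{1,\dots,n\}$ and all $p,M$,*
$$\Big\|\big(\bigstar_j[\![b_j(y_j)]\!]\big)_t-\prod_{J\in\mathcal P}\big(\bigstar_{j\in J}[\![b_j(y_j)]\!]\big)_t\Big\|_{L^p}\lesssim\langle t\rangle^{-M}.\tag{1.2}$$
*The product is commutative, associative, multilinear and unital. The correlation functions $\mathbb E_T^\rho\prod_jO_T^{b_j}(y_j)$ converge in $C^\infty$ on the set of distinct points.*

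When two points merge, the product expands in the same family of observables.

**Theorem 1.3.** *Let $b_1,b_2$ be cores, $\kappa\in\mathbb R$, $p<\infty$ and $\varepsilon>0$. There are a finite set $\mathfrak B$ of cores of dimension at most $\kappa$ and functions $C_b$, independent of $y$ and $\nu$, such that for each $t$, as $z\to0$,*
$$\Big\|\big([\![b_1(y+z)]\!]\star[\![b_2(y)]\!]\big)_t-\sum_{b\in\mathfrak B}C_b(z)[\![b(y)]\!]_t\Big\|_{L^p}\lesssim|z|^{2(\kappa-\kappa_{b_1}-\kappa_{b_2})-\varepsilon},$$
*and $|C_b(z)|\lesssim|z|^{2(\kappa_b-\kappa_{b_1}-\kappa_{b_2})-\varepsilon}$.*

The optimality of the Wick strip is stated as a conjecture in [13], following [17]. We confirm it for the massive model.

**Theorem 1.4.** *Let $\lambda\ne0$, and let $\alpha$ be real with $|\alpha|\ge4\pi/\beta$. Then for some $t$ and $\Psi\in\mathcal T_t$, the expectations $\mathbb E_T^\rho[\Psi\,{:}e^{i\alpha\varphi_T(y)}{:}_T]$ are unbounded along the subsequence.*

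The last result concerns convergence without subsequences.

**Theorem 1.5.** *For all $\lambda$ and $\rho$, the limit $\nu^\rho=\lim_{T\to\infty}\nu_T^\rho$ exists. It is reflection positive for every reflection that preserves $\rho$. If $\lambda\le0$, then $\nu=\lim_{\rho\to1}\nu^\rho$ exists, is Euclidean invariant and reflection positive, and satisfies $\nu(e^{\phi(f)})\le e^{\langle f,A^{-1}f\rangle/2}$. In that case $\nu_T^\rho\to\nu$ whenever $T\to\infty$, $\rho\to1$ and $T^{-\gamma}|\mathrm{supp}\,\rho|\to0$ for some $\gamma<\delta$.*

For $\lambda>0$ we do not prove uniqueness of the infinite-volume limit. The potential then has a double well, and several phases may coexist. We do not address clustering or the massless model.

## 1.1 Related literature

Ultraviolet stability in finite volume goes back to [3, 19]. Dimock and Hurd [8] developed a renormalisation group construction at small coupling. For all $\beta^2<8\pi$ and all couplings, the finite-volume measure was constructed by Pelaič [20] on the torus, and by Bonnefont, Rajamäki and Vargas [5] on bounded domains. Thus the existence of a finite-volume limit is not new. See [21] for a log-Sobolev inequality in the subcritical regime and [4] for the marginal case.

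The Polchinski equation was analysed in [6] and, up to $6\pi$, in [1]. Gubinelli and Meyer [12] constructed the process $\varphi$ on $\mathbb R^2$ for $\beta^2<6\pi$. Meyer [18] reached $\beta^2<\frac67\cdot8\pi$ in finite volume and renormalised the potential order by order up to $8\pi$. She identifies large fields as the obstruction, and lists the infinite-volume construction for all $\lambda$ and $\beta^2<8\pi$ as open.

Besides [13], composite fields are studied in [9] for $\beta^2<4\pi$ and in [2] at $\beta^2=4\pi$. The singular terms in the operator product expansion of first derivatives were obtained in [15] for $\beta^2<4\pi$.

Several ingredients below are borrowed.

- The martingale description of observables, the drift identity (5.2) and the use of translation invariance for smoothness come from [13].
- The backward equation for the remainder of the force comes from [12].
- The two correlation inequalities are due to Fröhlich and Park [10], building on Ginibre [11].
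- Mixed boundary conditions for composite operators are standard in the flow equation method [16].
- The gain from charged sectors appears in [8], and the parity cancellation in [5, 7, 18].

The main new steps are the comparison of the two signs of $\lambda$ (Lemma 2.2) and the use of a priori bounds to close the remainder equation (Proposition 4.1). Since these bounds are available before any expansion is made, the perturbative terms may grow polynomially in the field.

## 1.2 Notation

We write
$$\langle t\rangle=\sqrt{1+t^2},\qquad\mathfrak l_t=1+\log\langle t\rangle,\qquad w_t(x)=1+\langle t\rangle^{1/2}|x|,\qquad\lambda_t=\lambda e^{\beta^2G_t(0)/2}.$$
Then $|\lambda_t|\asymp|\lambda|\langle t\rangle^{1-\delta}$. Convolution operators and their kernels share a symbol. We write $\mathrm D$ for the functional derivative, $\Delta_t=\mathrm{Tr}(\dot G_t\mathrm D^2)$, $\mathbb E_t$ for conditional expectation given $(\varphi_u)_{u\le t}$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

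Constants are uniform in times, positions, $\rho$ and $T\ge T_0(\beta,m,\lambda)$. The exponent $\varepsilon>0$ is arbitrarily small. The exponents $\varepsilon$, $c$ and $N'$ may change from line to line.

# 2 A priori bounds

In this section we show that $\varphi_t$ has Gaussian tails, uniformly in both cutoffs. We use two descriptions of $\mathbb P_T^\rho$. By Girsanov's theorem,
$$\varphi_t=B_t-\int_0^t\dot G_sF_s\,ds,\qquad F_t(y)=-\beta\lambda_T\rho(y)\,\mathbb E_t[\sin\beta\varphi_T(y)],\tag{2.1}$$
where $B$ has law $\mathbb P^0$. Also, since the density depends only on $\varphi_T$,
$$\varphi_t=e^{-(1/t-1/T)A}\varphi_T+\zeta_t^T,\tag{2.2}$$
where $\zeta^T$ is the centred Gaussian bridge. It is independent of $\varphi_T$, and its law does not depend on $\lambda$ or $\rho$.

## 2.1 Negative coupling

**Lemma 2.1** ([10]). *Let $\lambda\le0$, and let $X$ be a real linear functional of the path with variance $\sigma^2$ under $\mathbb P^0$. Then $\mathbb E_T^\rho e^X\le e^{\sigma^2/2}$.*

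**Proof.** Let $g(x)=\mathbb E^0[X\varphi_T(x)]$ and $Z(g)=\mathbb E^0e^{-V_T(\varphi_T+g)}$. A Gaussian shift gives $\mathbb E_T^\rho e^X=e^{\sigma^2/2}Z(g)/Z(0)$. Expanding the exponential writes $Z(g)$ as an integral of phases $\exp(i\beta\sum_j\pm g(x_j))$ against a positive measure. Hence $Z(g)\le Z(0)$. □

## 2.2 Positive coupling

We compare the Langevin dynamics for $\lambda$ and $-\lambda$. The nonlinearity in the equation for their difference vanishes at $\pm\pi/\beta$, which suggests using these constants as barriers. The regularisation destroys the maximum principle, but the mass term absorbs the error.

**Lemma 2.2.** *Let $\lambda>0$ and $T\ge T_0$. Let $\psi(\tau,x)$ be real and measurable. Suppose that $U=0$ for $\tau\le0$ and that, in the mild sense,*
$$(\partial_\tau+A)U=e^{-A/T}\mathcal N,\qquad\mathcal N=\mathbf 1_{\tau>0}\,\beta\lambda_T\rho\,\big(\sin\beta(\psi+U)+\sin\beta\psi\big).$$
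*Then $|U|\le\pi/\beta$ and $|\partial^\mu U|\lesssim T^{|\mu|/2}$.*

**Proof.** Since $\mathcal N$ vanishes where $\beta U=\pm\pi$, each of the functions $Y=\pi/\beta\pm U$ solves
$$(\partial_\tau+A)Y=c_0+e^{-A/T}(aY),\qquad c_0=m^2\pi/\beta,\qquad|a|\le\Lambda:=\beta^2\lambda_T ,$$
for some function $a$. Put $h=T^{-1+\delta/2}$, so that $\Lambda h\to0$ and $Th=T^{\delta/2}$. We show that if $Y_0:=Y(\tau-h)$ lies between $0$ and $2\pi/\beta$, then $Y(\tau)\ge0$. Applying this to both signs and inducting over time steps of length $h$ gives $|U|\le\pi/\beta$.

Iterating Duhamel's formula and using positivity of the heat semigroup,
$$Y(\tau)\ge e^{-hA}Y_0+c_0he^{-m^2h}-\sum_{n\ge1}\frac{(\Lambda h)^n}{n!}\Big(e^{-(h+n/T)A}Y_0+c_0h\Big).$$
On $|x|^2\le4Th^2$, the kernel of $e^{-(h+n/T)A}$ is at most $e^{n|x|^2/4Th^2}\le e^n$ times that of $e^{-hA}$. Its mass outside this disc is at most $\exp(-(Th)^2/(Th+n))\le e^{n-Th/2}$. Therefore
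$$e^{-(h+n/T)A}Y_0\le e^n\Big(e^{-hA}Y_0+\frac{2\pi}\beta e^{-Th/2}\Big).$$
With $\eta=e^{e\Lambda h}-1\to0$, we obtain
$$Y(\tau)\ge(1-\eta)e^{-hA}Y_0+c_0h(e^{-m^2h}-\eta)-\frac{2\pi\eta}\beta e^{-Th/2}.$$
This is positive for large $T$.

The derivative bound follows from
$$U(\tau)=e^{-A/T}U(\tau-1/T)+\int_0^{1/T}e^{-(s+1/T)A}\mathcal N(\tau-s)\,ds$$
and $|\mathcal N|\lesssim T$. □

**Proposition 2.3.** *For all $\lambda\in\mathbb R$, $t\le T$, $p<\infty$, real $a$ and real Schwartz $f$,*
$$\|\partial^\mu\varphi_t(x)\|_p\lesssim\langle t\rangle^{|\mu|/2}\mathfrak l_t^{1/2},\qquad\|e^{a\varphi_t(x)}\|_p\lesssim\langle t\rangle^{pa^2/8\pi},\qquad\|\varphi_T(f)\|_2^2\lesssim\langle f,G_Tf\rangle+\|f\|_{L^1}^2 .\tag{2.3}$$
*Moreover,*
$$\|\partial^\mu\dot G_tF_t(x)\|_p\lesssim\langle t\rangle^{|\mu|/2}.\tag{2.4}$$

**Proof.** For $\lambda\le0$, (2.3) follows from Lemma 2.1 and (A.2). For $\lambda>0$, consider
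$$d\psi=-A\psi\,d\tau-e^{-A/T}\mathrm DV_T(\psi)\,d\tau+\sqrt2\,e^{-A/2T}dW ,$$
with $W$ a cylindrical Wiener process. The nonlinearity is bounded and Lipschitz in the supremum norm, so the equation is well posed.

We recall why it is reversible and ergodic for $\nu_T^\rho$, following [14]. By the formulas of Girsanov and Itô, the law of the solution has a density of the form
$$\exp\Big(\tfrac12V_T(\psi_0)-\tfrac12V_T(\psi_\tau)+\int_0^\tau\mathcal U(\psi_s)\,ds\Big)$$
with respect to the Ornstein–Uhlenbeck process. After multiplication by $e^{-V_T(\psi_0)}$ this is symmetric under time reversal, which gives reversibility. The two stationary path laws are equivalent on finite intervals, so they have the same invariant functions. These are constant, because the Ornstein–Uhlenbeck process is mixing.

Let $\psi$ be the stationary solution with coupling $-\lambda$. Let $\psi'$ solve the equation with coupling $\lambda$, with the same noise and initial value. Its initial law has a bounded density with respect to $\nu_T^\rho$. By the mean ergodic theorem, the time averages of its law converge to $\nu_T^\rho$ in total variation.

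Lemma 2.2 applies to $U=\psi'-\psi$. It gives
$$|\partial^\mu e^{-(1/t-1/T)A}U|\le C_\mu\langle t\rangle^{|\mu|/2}:$$
use the derivative bound on $U$ when $t\ge T/2$, and heat kernel smoothing otherwise. By (2.2), Fatou's lemma and Lemma 2.1, for real $\theta$,
$$\mathbb E_T^\rho e^{\theta\partial^\mu\varphi_t(x)}\le\exp\Big(\tfrac12\theta^2|\partial^{2\mu}G_t(0)|+C_\mu|\theta|\langle t\rangle^{|\mu|/2}\Big).$$
In the same way, $\mathbb E_T^\rho e^{\varphi_T(f)}\le\exp(\frac12\langle f,G_Tf\rangle+\frac\pi\beta\|f\|_{L^1})$. This proves (2.3).

We prove (2.4) in three ranges of $t$. For $t\ge T/2$, use $|F_t|\le\beta|\lambda_T|$ and (A.1). For $1\le t\le T/2$, the martingale property of $F$ gives $\mathbb E_t[\varphi_{2t}-\varphi_t]=-G_{t,2t}F_t$. Hence
$$\dot G_tF_t=-t^{-1}\omega(A/t)\,\mathbb E_t[\varphi_{2t}-\varphi_t],\qquad\omega(a)=\frac a{e^{a/2}-1}.$$
By scaling, the kernel of $\partial^\mu\omega(A/t)$ has $L^1$ norm $O(t^{|\mu|/2})$, so (2.3) applies. For $t\le1$, use $\dot G_tF_t=t^{-2}e^{-(1/t-1)A}\mathbb E_t[\dot G_1F_1]$. □

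# 3 The flow equations

This section is deterministic. We solve the Polchinski equation and the observable flow equation to all orders with one localisation estimate.

## 3.1 Quasi-local functionals

A *monomial* at $y$ is a finite product of factors $e^{ia\phi(y+x)}$, $a\in\mathbb C$, and $\partial^\mu\phi(y+x)$, $\mu\in\mathbb N_0^2$. The list of the $a$ and $\mu$ is its *type*, and the $x$ are its *positions*. Its *charge* is $\sum a$, its *degree* is $\sum|\mu|$, and its *radius* $r$ is $\max|x|$. Cores are the monomials of radius zero. Non-real $a$ will occur only at positions in a bounded set.

A *quasi-local functional* at $y$ is a finite sum, over types, of integrals of monomials against complex measures $\sigma$ on the positions. Set
$$\|f\|_{t,N}=\sum_{\text{types}}\langle t\rangle^{\deg/2}\int w_t(r)^N\,d|\sigma| .$$
A functional has many representations. Each operation below is an explicit linear or bilinear map on the measures, and norms refer to the resulting representation. Constants may depend on the finite set of types involved.

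A family $f_t(y)$, measurable in $(t,y)$, has *order* $\kappa$ if it involves finitely many types and $\|f_t(y)\|_{t,N}\lesssim\langle t\rangle^{\kappa+\varepsilon}$ for all $N$ and $\varepsilon$. A family of order $\kappa$ depending on $T$ *converges* if, for some $\eta>0$, the family $T^\eta(f^T-f^{T'})$ has order $\kappa+\eta$ on $[0,T]$, uniformly in $T'\ge T$.

Let $f$ be quasi-local at $y$ and $g$ at $y+z$. The contraction $\langle\mathrm Df,\dot G_t\mathrm Dg\rangle$ joins a factor of $f$ to a factor of $g$ by a derivative of $\dot G_t(x-x'-z)$. Since $w_t(z)\le w_t(x)w_t(x')w_t(x-x'-z)$, (A.1) gives
$$\|\langle\mathrm Df,\dot G_t\mathrm Dg\rangle\|_{t,N}\lesssim\langle t\rangle^{-1}w_t(z)^{-N}\|f\|_{t,N'}\|g\|_{t,N'}.\tag{3.1}$$
Define
$$\mathbf B_t(f,v)(y)=\int\langle\mathrm Df(y),\dot G_t\mathrm Dv(y')\rangle\,dy' .$$
If $f$ and $v$ have orders $\kappa$ and $\kappa'$, then $\mathbf B(f,v)$ has order $\kappa+\kappa'-2$ by (3.1). It converges if $f$ and $v$ do.

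## 3.2 Localisation

Let $P_{t,s}$ be convolution with the centred Gaussian measure of covariance $G_{t,s}$. By Wick's formula, it maps a monomial with exponentials $(a_j,x_j)$ to
$$\exp\Big(-\tfrac12\sum_{j,k}a_ja_kG_{t,s}(x_j-x_k)\Big)\tag{3.2}$$
times a sum of monomials obtained by deleting factors $\partial^\mu\phi$. By (A.2), deleting total degree $d$ produces a coefficient $O(\langle s\rangle^{d/2}\mathfrak l_s^c)$. The same formula with $-G_t$ in place of $G_{t,s}$ defines ${:}b{:}_t$. We have $P_{t,s}{:}b{:}_s={:}b{:}_t$.

Let $\pi_b(f)$ be the coefficient of the core $b$ in the Taylor expansion of $f$ in the positions. It does not depend on the representation. Indeed, $\sum_{\deg b=d}\pi_b(f)b$ is the coefficient of $\theta^d$ when $f$ is evaluated on the field $x\mapsto\phi(y+\theta(x-y))$. For $\kappa\in\mathbb R$ put
$$\Pi_t^\kappa f=\sum_{\kappa_b\le\kappa}\pi_b(P_{0,t}f)\,{:}b{:}_t .$$
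This is a finite sum.

**Lemma 3.1.** *There is $\kappa_+>\kappa$, depending only on $\kappa$ and the charges in $f$, such that for $t\le s$,*
$$|\pi_b(P_{0,s}f)|\lesssim\langle s\rangle^{-\kappa_b}\mathfrak l_s^c\|f\|_{s,N'},\qquad\|{:}b{:}_t\|_{t,N}\lesssim\langle t\rangle^{\kappa_b}\mathfrak l_t^c,\tag{3.3}$$
$$\|P_{t,s}(1-\Pi_s^\kappa)f\|_{t,N}\lesssim\big(\langle t\rangle/\langle s\rangle\big)^{\kappa_+}\mathfrak l_s^c\,\|f\|_{s,N'}.\tag{3.4}$$

**Proof.** We may assume that $f$ has a single charge $Q$. Write the sum in (3.2) as
$$Q^2G_{t,s}(0)-\sum_{j,k}a_ja_k\big(G_{t,s}(0)-G_{t,s}(x_j-x_k)\big).$$
By (A.2), the second term costs at most a fixed power of $w_s(r)$. Hence
$$\|P_{t,s}f\|_{s,N}\lesssim\big(\langle t\rangle/\langle s\rangle\big)^{\mathrm{Re}(Q^2)/8\pi}\mathfrak l_s^c\|f\|_{s,N'}.\tag{3.5}$$

Let $d\ge0$ be the least integer with $\kappa_+:=\mathrm{Re}(Q^2)/8\pi+d/2>\kappa$. For $g$ of charge $Q$, multiply the positions by $\theta\in[0,1]$ and apply Taylor's formula in $\theta$, with integral remainder. Each derivative raises the degree by one and produces a factor bounded by $r\le\langle s\rangle^{-1/2}w_s(r)$. Thus $g=\sum_{\kappa_b\le\kappa}\pi_b(g)b+\mathrm{Rem}\,g$, where all monomials of $\mathrm{Rem}\,g$ have degree at least $d$, and
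$$|\pi_b(g)|\lesssim\langle s\rangle^{-\deg b/2}\|g\|_{s,N'},\qquad\|\mathrm{Rem}\,g\|_{t,N}\lesssim\big(\langle t\rangle/\langle s\rangle\big)^{d/2}\|g\|_{s,N'}.\tag{3.6}$$
The first bound in (3.3) follows from (3.5) at $t=0$. The second follows from Wick's formula. Together they give $\|\Pi_t^\kappa g\|_{t,N}\lesssim\mathfrak l_t^c\|g\|_{t,N'}$.

The operator $\Pi_t^\kappa$ fixes every core of dimension at most $\kappa$, because $P_{0,t}$ preserves the charge and does not raise the degree. Also $P_{t,s}\Pi_s^\kappa=\Pi_t^\kappa P_{t,s}$. Therefore
$$P_{t,s}(1-\Pi_s^\kappa)f=(1-\Pi_t^\kappa)\,\mathrm{Rem}\,P_{t,s}f ,$$
and (3.4) follows from (3.5) and (3.6). □

For a family $S$ on $[0,s]$, define
$$(\mathcal I^\kappa S)_t=-\int_t^sP_{t,u}(1-\Pi_u^\kappa)S_u\,du+\sum_{\kappa_b\le\kappa}\Big(\int_0^t\pi_b(P_{0,u}S_u)\,du\Big){:}b{:}_t .\tag{3.7}$$

**Lemma 3.2.** *If $S$ has order $\kappa-1$, both terms in (3.7) have order $\kappa$, uniformly in $s$. The sum $q=\mathcal I^\kappa S$ solves $(\partial_t+\frac12\Delta_t)q=S$, with*
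$$\pi_b(q_0)=0\quad(\kappa_b\le\kappa),\qquad q_s=\sum_{\kappa_b\le\kappa}c_b\,{:}b{:}_s,\qquad|c_b|\lesssim\langle s\rangle^{\kappa-\kappa_b+\varepsilon}.$$
*If $s=T$ and $S$ converges, so do both terms.*

**Proof.** The equation and the boundary values follow from (3.7). The bounds follow by integrating (3.3) and (3.4), using $\kappa_b\le\kappa<\kappa_+$. For convergence, take $\eta<\kappa_+-\kappa$. The same estimates bound the contribution of $S^T-S^{T'}$. The remaining integral over $[T,T']$ is at most $C\langle t\rangle^{\kappa_+}T^{\kappa-\kappa_++\varepsilon}\lesssim T^{-\eta}\langle t\rangle^{\kappa+\eta+\varepsilon}$. □

## 3.3 The Polchinski equation

Put $v_t^{[1]}(y)=\rho(y){:}\cos\beta\phi(y){:}_t$. For $\ell\ge2$ put
$$S^{[\ell]}=\tfrac12\sum_{j+k=\ell}\mathbf B(v^{[j]},v^{[k]}),\qquad v_t^{[\ell]}=-\int_t^TP_{t,u}(1-\Pi_u^{1-\ell\delta})S_u^{[\ell]}\,du .$$
These definitions also make sense for $\rho\equiv1$. We denote that family by $\bar v^{[\ell]}$.

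**Proposition 3.3.** *The family $v^{[\ell]}$ has order $1-\ell\delta$, is even in $\phi$, and converges as $T\to\infty$. For $\ell\ge2$, it solves $(\partial_t+\frac12\Delta_t)v^{[\ell]}=S^{[\ell]}$ up to a term independent of $\phi$. If $v'$ is built from $\rho'$ and $\mathsf d(y)=\mathrm{dist}(y,\{\rho\ne\rho'\})$, then*
$$\|v_t^{[\ell]}(y)-v_t'^{[\ell]}(y)\|_{t,N}\lesssim\langle t\rangle^{1-\ell\delta+\varepsilon}w_t(\mathsf d(y))^{-N}.\tag{3.8}$$

**Proof.** By induction $S^{[\ell]}$ has order $-\ell\delta$, so Lemma 3.2 applies. The charges are $\beta n$ with $|n|\le\ell$, and there are no undifferentiated polynomial factors. A core with $n\ne0$ has dimension at least $1-\delta$. So for $\ell\ge2$, the only cores of dimension at most $1-\ell\delta$ that can occur are $1$ and $\partial_i\phi$. The latter is odd, so its coefficient vanishes. Thus the omitted second term of (3.7) is independent of $\phi$.

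The bound (3.8) is clear for $\ell=1$. It passes through $\mathbf B$ by (3.1) and $w_t(\mathsf d(y))\le w_t(\mathsf d(y+z))w_t(z)$. It passes through the integral over $u\ge t$ because $w_u\ge w_t$. □

Taking $\rho'=0$ shows that $V_t^{[\ell]}=\int v_t^{[\ell]}(y)\,dy$ is well defined. For Schwartz $h$, differentiating the equation gives
$$\big(\partial_t+\tfrac12\Delta_t\big)\mathrm DV^{[\ell]}[h]=\sum_{j+k=\ell}\mathrm D^2V^{[j]}\big[h,\dot G_t\mathrm DV^{[k]}\big].\tag{3.9}$$

## 3.4 Observable flow equations

Let $s\le T$. A *hierarchy* of order $\kappa$ on $[0,s]$ is a sequence of families $q^{[\ell]}$, $\ell\ge0$, of orders $\kappa-\ell\delta$, such that
$$\big(\partial_t+\tfrac12\Delta_t\big)q^{[\ell]}=\sum_{j=1}^\ell\mathbf B_t(q^{[\ell-j]},v^{[j]}).\tag{3.10}$$
We also require that $q_s^{[\ell]}=0$ for large $\ell$, and that $\sum|\mathrm{Im}\,a|$ is bounded over all monomials, independently of $\ell$. Its *terminal value* is $\sum_\ell\lambda^\ell q_s^{[\ell]}$, and we write $q^{\le L}=\sum_{\ell\le L}\lambda^\ell q^{[\ell]}$. A *$\bar v$-hierarchy* is defined with $\bar v$ in place of $v$.

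**Proposition 3.4.** *Let $q^{[0]}$ have order $\kappa$ and solve $(\partial_t+\frac12\Delta_t)q^{[0]}=0$. Define $q^{[\ell]}$ by applying $\mathcal I^{\kappa-\ell\delta}$ to the right side of (3.10). This is a hierarchy, and for $\ell\ge1$,*
$$q_s^{[\ell]}=\sum_{\kappa_b\le\kappa-\ell\delta}c_b^{[\ell]}\,{:}b{:}_s,\qquad|c_b^{[\ell]}|\lesssim\langle s\rangle^{\kappa-\ell\delta-\kappa_b+\varepsilon}.\tag{3.11}$$
*The charges of $q^{[\ell]}$ differ from those of $q^{[0]}$ by $\beta n$ with $|n|\le\ell$. If $s=T$ and $q^{[0]}$ converges, so does each $q^{[\ell]}$. The same holds with $\bar v$.*

**Proof.** The right side of (3.10) has order $\kappa-\ell\delta-1$, so Lemma 3.2 applies inductively. No operation increases $\sum|\mathrm{Im}\,a|$ or the number of undifferentiated polynomial factors. The dimensions of the cores that occur are therefore bounded below, and the sum in (3.11) is empty for large $\ell$. □

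We call $q^{[0]}$ the *seed*. Let $q^b$ be the $\bar v$-hierarchy on $[0,T]$ with seed ${:}b{:}_t$, and define $O_T^b$ to be its terminal value. This has the form (1.1).

The measures representing $q^b$ do not depend on $y$. So $\partial_y$ acts only on the monomials, where it raises the degree by one. Hence $\partial_y^\mu q^b$ is a convergent $\bar v$-hierarchy of order $\kappa_b+|\mu|/2$, with terminal value $\partial_y^\mu O_T^b$.

**Proof of Theorem 1.1, item 3.** Let $b=\phi^ke^{i\alpha\phi}$. A core $b'$ of charge $\alpha+\beta n$, with $|n|\le\ell$, satisfies
$$\kappa_{b'}-\kappa_b+\ell\delta\ge|n|\Big(1-\frac{\beta|\mathrm{Re}\,\alpha|}{4\pi}\Big)+(\ell-|n|)\delta .$$
This is positive for $\ell\ge1$, so the sum in (3.11) is empty. □

# 4 The effective force

We now compare the true force with its perturbative approximations. Fix an integer $n_*$ at least as large as all degrees involved. For a random field $g$ and a Schwartz function $h$, put
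$$|g|_{t,p}=\max_{|\mu|\le n_*}\langle t\rangle^{-|\mu|/2}\sup_x\|\partial^\mu g(x)\|_p,\qquad[h]_t=\max_{|\mu|\le n_*}\langle t\rangle^{-|\mu|/2}\int\sup_x\frac{|\partial^\mu h(y+x)|}{w_t(x)^3}\,dy .$$
The quantity $[h]_t$ decreases in $t$. By (A.1),
$$[\partial^\mu\dot G_t(x-\cdot)]_t\lesssim\langle t\rangle^{|\mu|/2-2}.\tag{4.1}$$
By Minkowski's and Hölder's inequalities and (2.3),
$$\|f(\varphi_t)\|_p\lesssim\langle t\rangle^{c_p+\varepsilon}\|f\|_{t,0},\qquad\|\mathrm Df(\varphi_t)[g]\|_p\lesssim\langle t\rangle^{c_p+\varepsilon}\|f\|_{t,0}\,|g|_{t,2p}.\tag{4.2}$$
Here $c_p=p\max(\sum|\mathrm{Im}\,a|)^2$, with the maximum over the types in $f$. In the same way,
$$\|\mathrm DV_t^{[j]}(\varphi_t)[h]\|_p\lesssim\langle t\rangle^{1-j\delta+\varepsilon}[h]_t,\qquad|\dot G_t\mathrm DV_t^{[j]}(\varphi_t)|_{t,p}\lesssim\langle t\rangle^{-1-j\delta+\varepsilon}.\tag{4.3}$$

We will apply Itô's formula to solutions of (3.9) and (3.10). Duhamel's formula $q_t=P_{t,s}q_s-\int_t^sP_{t,u}S_u\,du$ represents them by measures that are absolutely continuous in $t$. So Itô's formula can be applied to each monomial and then integrated. The moment bounds justify the stochastic Fubini theorem and make the stochastic integrals martingales. We write $\mathscr Lq$ for the drift of $q_t(\varphi_t)$.

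**Proposition 4.1.** *Let $R_t^{(k)}=F_t-\sum_{j=1}^k\lambda^j\mathrm DV_t^{[j]}(\varphi_t)$. For all $k\ge0$ and $p<\infty$,*
$$\|R_t^{(k)}(h)\|_p\lesssim\langle t\rangle^{1-(k+1)\delta+\varepsilon}[h]_t,\qquad|\dot G_tR_t^{(k)}|_{t,p}\lesssim\langle t\rangle^{-1-(k+1)\delta+\varepsilon}.\tag{4.4}$$

**Proof.** By (4.3) it suffices to treat $k=L$ with $(L+1)\delta>1$. The process $F$ is a martingale and $R_T^{(L)}=0$. Itô's formula and (3.9) give
$$R_t^{(L)}(h)=-\mathbb E_t\int_t^T\sum_{j=1}^L\lambda^j\,\mathrm D^2V_s^{[j]}(\varphi_s)\big[h,\dot G_sR_s^{(L-j)}\big]\,ds .$$
Substitute
$$R^{(L-j)}=R^{(L)}+\sum_{k=L-j+1}^L\lambda^k\mathrm DV^{[k]} .$$
The terms containing $\mathrm DV^{[k]}$ have $j+k\ge L+1$. By Hölder's inequality and (4.3), they are $O(\langle s\rangle^{-(L+1)\delta+\varepsilon}[h]_t)$ in $L^p$.

For the other terms, Hölder's inequality would raise the exponent $p$, so we truncate instead. Put $g_s=\dot G_sR_s^{(L)}$. By (2.4) and (4.3), $|g_s|_{s,2p}\lesssim1$. Each monomial of $\mathrm D^2V_s^{[j]}$ multiplies a derivative of $g_s$ by a variable $X$ which, after division by $\langle s\rangle^{\deg/2}$, has all moments bounded by powers of $\mathfrak l_s$. Markov's inequality gives $\|X\mathbf 1_{|X|>\langle s\rangle^\varepsilon}\|_{2p}\lesssim\langle s\rangle^{-N}$ for every $N$. Hence
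$$\|X\,\partial^\mu g_s(x)\|_p\lesssim\langle s\rangle^{|\mu|/2}\big(\langle s\rangle^\varepsilon|g_s|_{s,p}+\langle s\rangle^{-N}\big).$$

Set $u(s)=\langle s\rangle^2|g_s|_{s,p}$, which is bounded on $[0,T]$. Since $v^{[j]}$ has order at most $1-\delta$, we obtain
$$\|R_t^{(L)}(h)\|_p\lesssim[h]_t\int_t^T\Big(\langle s\rangle^{-(L+1)\delta+\varepsilon}+\langle s\rangle^{-1-\delta+\varepsilon}u(s)\Big)ds .\tag{4.5}$$
Take $h=\partial^\mu\dot G_t(x-\cdot)$. By (4.1), $u(t)$ is bounded by a constant times the integral in (4.5). The coefficient of $u(s)$ is integrable on $\mathbb R_+$, so the backward Grönwall inequality gives $u(t)\lesssim\langle t\rangle^{1-(L+1)\delta+\varepsilon}$. Inserting this in (4.5) finishes the proof. □

# 5 Observables and their products

## 5.1 Estimates with cutoffs

**Proposition 5.1.** *Let $q^1,\dots,q^n$ be hierarchies on $[0,s]$ at points $y_1,\dots,y_n$, with terminal values $O^j$. We also allow $\bar v$-hierarchies at points with $\mathrm{dist}(y_j,\{\rho\ne1\})\ge1$. Given $p$ and $M$, for all large $L$ there is $K$ such that, for every $N$ and $t\le s$,*
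$$\Big\|\mathbb E_t\prod_jO^j(\varphi_s)-\prod_jq_t^{j,\le L}(\varphi_t)\Big\|_p\lesssim\langle t\rangle^{-M}+\sum_{i<j}\int_t^s\langle u\rangle^Kw_u(y_i-y_j)^{-N}du .\tag{5.1}$$

**Proof.** For one hierarchy of order $\kappa$, (2.1) and (3.10) give
$$\mathscr Lq^{\le L}=-\sum_{\ell\le L}\lambda^\ell\,\mathrm Dq^{[\ell]}\big[\dot G_tR_t^{(L-\ell)}\big].\tag{5.2}$$
A $\bar v$-hierarchy has additional terms $\mathbf B(q^{[\ell]},v^{[j]}-\bar v^{[j]})$. By (3.1) and (3.8), they decay faster than any power of $t$. Thus (4.2) and (4.4) yield
$$\|q_t^{\le L}(\varphi_t)\|_p\lesssim\langle t\rangle^{\kappa+c_p+\varepsilon},\qquad\|\mathscr Lq_t^{\le L}\|_p\lesssim\langle t\rangle^{\kappa+c_p-1-(L+1)\delta+\varepsilon},\tag{5.3}$$
where $c_p$ does not depend on $L$.

The drift of the product is
$$\sum_j\mathscr Lq^{j,\le L}\prod_{k\ne j}q^{k,\le L}+\sum_{i<j}\langle\mathrm Dq^{i,\le L},\dot G_t\mathrm Dq^{j,\le L}\rangle\prod_{k\ne i,j}q^{k,\le L}.$$
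By Hölder's inequality and (5.3), the first sum is $O(\langle t\rangle^{-M-1})$ in $L^p$ for large $L$. The second is bounded by (3.1) and (4.2). Integrate from $t$ to $s$. □

For fixed distinct points, the right side of (5.1) is $O(\langle t\rangle^{-M})$.

## 5.2 Passage to the limit

**Proof of Theorem 1.1, item 1.** Apply the last bound in (2.3) to Littlewood–Paley kernels. This bounds the second moment of $\varphi_T$ in each space $H^{-\varepsilon}(\langle x\rangle^{-n})$. Compact embeddings between these spaces give tightness.

Fix a convergent subsequence with limit $\nu$. Let $\varphi_\infty$ have law $\nu$, and set
$$\varphi_t=e^{-A/t}\varphi_\infty+\zeta_t,\tag{5.4}$$
where $\zeta$ is an independent copy of the bridge $B_t-e^{-A/t}B_\infty$. This process is continuous and tends to $\varphi_\infty$. It is Markov, because given $\varphi_t$ the past is a Gaussian bridge independent of the future.

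By (2.3) and Sobolev embedding, each $\varphi_t$ is tight in $C^\infty(\mathbb R^2)$ under the measures $\mathbb P_T^\rho$. By (2.2), the finite-dimensional distributions converge to those of (5.4). The bounds (2.3) pass to the limit. □

**Proof of Theorem 1.1, item 2, and Theorem 1.2.** Take hierarchies of the form $\partial_y^\mu q^b$ at distinct points. Let $\mathcal Q_s^T$ be the product of their truncations at order $L$. It converges to a limit $\mathcal Q_s$ in all norms $\|\cdot\|_{s,N}$. In these norms, $\mathcal Q_s$ is approximated by functionals of bounded radius, which are continuous on $C^\infty(\mathbb R^2)$. So (4.2) and uniform integrability give, for $\Psi$ in any $\mathcal T_t$,
$$\mathbb E_T^\rho[\Psi\,\mathcal Q_s^T(\varphi_s)]\to\mathbb E[\Psi\,\mathcal Q_s(\varphi_s)].$$
Apply (5.1) at times $s\le s'$, test against $\Psi\in\mathcal T_s$, and pass to the limit. By duality, for $1<p<\infty$,
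$$\|\mathbb E_s\mathcal Q_{s'}(\varphi_{s'})-\mathcal Q_s(\varphi_s)\|_p\lesssim\langle s\rangle^{-M}.$$
Hence $\mathfrak Q_t=\lim_{s\to\infty}\mathbb E_t\mathcal Q_s(\varphi_s)$ exists in $L^p$. It is a martingale, and $\|\mathfrak Q_t-\mathcal Q_t(\varphi_t)\|_p\lesssim\langle t\rangle^{-M}$.

Use (5.1) at time $s$, remove the cutoffs, and then let $s\to\infty$. This gives
$$\mathbb E_T^\rho\Big[\Psi\prod_jO^j(\varphi_T)\Big]\to\mathbb E[\Psi\,\mathfrak Q_t],\qquad\Psi\in\mathcal T_t .$$
In particular $\mathfrak Q$ does not depend on $p$, $M$ or $L$.

For large $L$, both terms in (1.2) are within $O(\langle t\rangle^{-M})$ of $\mathcal Q_t(\varphi_t)$, by Hölder's inequality and (5.3). Two martingales whose difference tends to zero in $L^1$ are equal. So (1.2) characterises the product and gives its algebraic properties, with unit $[\![1]\!]=1$.

Finally, every derivative of a cutoff correlation function is a correlation of the kind just treated. By (5.1) at $t=0$, these derivatives are locally uniformly bounded away from the diagonal. They converge pointwise, so the convergence holds in $C^\infty$. □

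**Proof of Theorem 1.1, item 5.** The same argument applies to $F_T(h)$, by (4.4) and Proposition 3.3. It gives a martingale $F_t(h)$ which satisfies (4.4) with $T=\infty$ and $v=\bar v$.

The counterterms of $e^{\pm i\beta\phi}$ have dimension less than $1-\delta$, so they are combinations of $1$ and $\partial_i\phi$. Invariance under reflection through $y$ excludes $\partial_i\phi$. The symmetry $\phi\mapsto-\phi$ shows that the two constants agree. Thus the renormalised sine is ${:}\sin\beta\phi{:}_T$, and (2.1) gives $F(y)=-\beta\lambda[\![\sin\beta\phi(y)]\!]$.

With cutoffs, for each real test function $h$, the process
$$e^{i\varphi_t(h)}+\int_0^t\Big(iF_s(\dot G_sh)+\tfrac12\langle h,\dot G_sh\rangle\Big)e^{i\varphi_s(h)}\,ds$$
is a martingale. Tested against $\mathcal T_t$, this property passes to the limit by dominated convergence. By Lévy's characterisation, $B_t=\varphi_t+\int_0^t\dot G_sF_s\,ds$ is a Brownian martingale with covariance $G_t$.

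Suppose that $\lambda\ne0$ and $\nu$ is Gaussian. Then $\varphi$ is a Gaussian process, centred by symmetry. The field $G_{t,2t}F_t=-\mathbb E_t[\varphi_{2t}-\varphi_t]$ lies in its Gaussian space. So does $F_t(h)$ whenever $\hat h\in C_c^\infty$. The map $y\mapsto F_t(y)$ is bounded and continuous in $L^2$ by item 2, so $F_t(y)$ is a centred Gaussian variable. Its germ gives
$$F_t(y)=-\beta\lambda_t\sin\beta\varphi_t(y)+O(t^{1-2\delta+\varepsilon})\quad\text{in }L^2 .$$
Thus the bounded variable $\sin\beta\varphi_t(y)$ is within $o(1)$ of a centred Gaussian, which forces it to tend to zero in $L^2$. This contradicts (5.4), because the variance of the independent summand $\zeta_t(y)$ tends to $(\log2)/4\pi>0$. □

The limiting process satisfies the equation in (2.1) and the bounds (2.3) and (4.4). Therefore Proposition 5.1 also holds in the limit. Its proof gives the coherence estimate [13, (2.10)] for our germs and their products, and (1.2) is the compatibility condition [13, (2.13)].

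# 6 Linear independence and the Wick threshold

**Proof of Theorem 1.1, item 4.** Suppose that a nontrivial finite sum $\sum d_b[\![b(y)]\!]$ vanishes. Let $\kappa$ be the largest dimension with $d_b\ne0$. In terms of the rescaled jet $J_t=(t^{-|\mu|/2}\partial^\mu\varphi_t(y))_{|\mu|\le n_*}$, write
$$t^{-\kappa}\sum_bd_b\,{:}b{:}_t(\varphi_t)=f_t(J_t).$$
The functions $f_t$ lie in a fixed finite-dimensional, translation invariant space $\mathcal E$ of exponential polynomials. Among the cores of dimension $\kappa$ in the sum, choose one with the most polynomial factors. Its coefficient in $f_t$ has modulus of order one. Hence $\|f_t\|_{\mathcal E}\gtrsim1$.

By (2.3), $|J_t|\le(\log t)^{2/3}$ with probability tending to one. In the germs $q^b$, non-real exponents sit only at $y$, so on this event they contribute a factor $t^{o(1)}$. The terms with $\ell\ge1$ have order at most $\kappa-\delta$. The assumed relation therefore gives
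$$f_t(J_t)=O(t^{-\delta/2})\quad\text{in probability}.\tag{6.1}$$

By (5.4), $J_t=J_t'+\Gamma_t$, where $\Gamma_t$ is the rescaled jet of $\zeta_t$ and is independent of $J_t'$. The rescaled spectral density of $\zeta_t$ tends to $|k|^{-2}(e^{-|k|^2}-e^{-2|k|^2})>0$. So $\Gamma_t$ converges in law to a nondegenerate Gaussian vector.

A nonzero element of $\mathcal E$ vanishes only on a null set. By compactness of the unit sphere, there is $c>0$ such that
$$\mathbb P\big(|g(\Gamma_t)|\ge c\|g\|_{\mathcal E}\big)\ge\tfrac12$$
for all $g\in\mathcal E$ and all large $t$. Translation by a vector of length $R$ has norm at most $e^{C(1+R)}$ on $\mathcal E$, and so does its inverse. Hence $\|f_t(J_t'+\cdot)\|_{\mathcal E}\ge t^{-o(1)}$ with probability tending to one. Conditioning on $J_t'$ contradicts (6.1). □

**Proof of Theorem 1.4.** By symmetry assume $\alpha>0$. Put $b=e^{i\alpha\phi}$, $b_0=e^{i(\alpha-\beta)\phi}$ and
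$$\theta=\kappa_b-\kappa_{b_0}-\delta=\frac{\alpha\beta}{4\pi}-1\ge0 .$$
We first compute the coefficient $c^{[1]}$ of $b_0$ in the first counterterm of $b$. The solution of (3.10) at $\ell=1$ is
$$q_t^{[1]}=P_{t,T}q_T^{[1]}-\int\mathrm{Cov}_{t,T}\big({:}b(y){:}_T,\ {:}\cos\beta\phi(y+x){:}_T\big)\,dx ,$$
where $\mathrm{Cov}_{t,T}(f,g)=P_{t,T}(fg)-P_{t,T}f\,P_{t,T}g$. The condition $\pi_{b_0}(q_0^{[1]})=0$ gives
$$c^{[1]}=\frac12\int\big(e^{\alpha\beta G_T(x)}-1\big)\,dx .$$
The integrand is nonnegative, and $G_T(x)\ge-\frac1{2\pi}\log|x|-C$ for $T^{-1/2}\le|x|\le1$. Thus $c^{[1]}\gtrsim T^\theta$ if $\theta>0$, and $c^{[1]}\gtrsim\log T$ if $\theta=0$.

Invert the triangular system (1.1) to write ${:}b{:}_T=\sum_{b'}d_{b'}(T)O_T^{b'}$, with $b'$ in a fixed finite set. By (3.11), the term of order $\lambda^\ell$ in $d_{b_0}$ is $O(T^{\theta-(\ell-1)\delta+\varepsilon})$, and it vanishes unless $(\ell-1)\delta\le\theta$. The first-order term is $-\lambda c^{[1]}$. Therefore $|d_{b_0}(T)|\to\infty$.

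The spaces of linear relations among the variables $[\![b'(y)]\!]_t$ decrease in $t$. By item 4, they are trivial for large $t$. For such $t$, choose $\Psi_{b'}\in\mathcal T_t$ with $\mathbb E[\Psi_{b'}[\![b''(y)]\!]_t]=\delta_{b'b''}$. The vector with entries $\mathbb E_T^\rho[\Psi_{b'}\,{:}b{:}_T(\varphi_T)]$ equals $(I+o(1))\,d(T)$. At least one entry is therefore unbounded. □

# 7 The operator product expansion

We first show that, seen from a fixed scale, a quasi-local functional at a much finer scale is close to a combination of cores. The next lemma holds both with cutoffs and in the limit.

**Lemma 7.1.** *Let $f$ be quasi-local at $y$, and let $1\le s\le T$, $\kappa\in\mathbb R$ and $p<\infty$. There are numbers $e_b(f)$, indexed by finitely many cores with $\kappa_b\le\kappa$, such that for $t\le s$,*
$$\Big\|\mathbb E_t\Big[f(\varphi_s)-\sum_be_b(f)\,{:}b{:}_s(\varphi_s)\Big]\Big\|_p\lesssim_ts^{-\kappa}\|f\|_{s,N},\qquad|e_b(f)-\pi_b(P_{0,s}f)|\lesssim s^{-\kappa_b-\delta+\varepsilon}\|f\|_{s,N}.$$
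*Here $N$ depends only on $\kappa$, $p$ and the types in $f$. If $f$ is even in $\phi$, so is $\sum_be_b(f)b$.*

**Proof.** By (3.4), $q_u^{[0]}=s^\kappa P_{u,s}(1-\Pi_s^\kappa)f$ is a seed of order $\kappa$ on $[0,s]$. Its bounds are linear in the norms of $f$ and otherwise uniform in $s$. By Proposition 3.4, the terminal value of its hierarchy is $s^\kappa(f-\sum_be_b(f){:}b{:}_s)$, where
$$e_b(f)=\pi_b(P_{0,s}f)-s^{-\kappa}\sum_{\ell\ge1}\lambda^\ell c_b^{[\ell]} .$$
Apply (3.11), (5.1) and (5.3). These estimates use only finitely many norms of $f$. Every operation preserves evenness. □

**Proof of Theorem 1.3.** Let $b_i$ have charge $\alpha_i$ and $k_i$ undifferentiated polynomial factors. Let $\mathfrak B$ consist of the cores of dimension at most $\kappa$, with charge in $\alpha_1+\alpha_2+\beta\mathbb Z$ and at most $k_1+k_2$ such factors. Choose $M$ and then $L$ large.

For $b\in\mathfrak B$, apply Lemma 7.1 to $q_s^{b,\le L}$. At time $s$, this germ is within $O(s^{-M})$ of $[\![b]\!]_s$. Hence
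$$[\![b]\!]_t=\sum_{b'\in\mathfrak B}E_{bb'}\,\mathbb E_t{:}b'{:}_s(\varphi_s)+O(s^{\kappa_b-\kappa+\varepsilon}),\qquad E_{bb'}=\delta_{bb'}+O(s^{\kappa_b-\kappa_{b'}-\delta+\varepsilon}),$$
with the first error in $L^p$. After conjugation by $\mathrm{diag}(s^{\kappa_b})$, the matrix $E$ tends to the identity. So for large $s$,
$$\mathbb E_t{:}b{:}_s(\varphi_s)=\sum_{b'}(E^{-1})_{bb'}[\![b']\!]_t+O(s^{\kappa_b-\kappa+\varepsilon}),\qquad|(E^{-1})_{bb'}|\lesssim s^{\kappa_b-\kappa_{b'}}.\tag{7.1}$$

Now take $s=|z|^{-2-\eta}$ with $\eta>0$, and put $f=q_s^{b_1,\le L}(y+z)\,q_s^{b_2,\le L}(y)$. This is quasi-local at $y$, with
$$\|f\|_{s,N}\lesssim s^{\kappa_{b_1}+\kappa_{b_2}+\varepsilon}|z|^{-\eta N/2}.$$
Take $N$ from Lemma 7.1, and then choose $\eta$ so small that all losses involving $\eta$ fit into $|z|^{-\varepsilon}$.

For $u\ge s$ we have $w_u(z)\ge(u/s)^{1/2}|z|^{-\eta/2}$. The decay exponent in (5.1) is arbitrary, so the product martingale at time $s$ is within $O(s^{-M})$ of $f(\varphi_s)$. Apply Lemma 7.1 to $f$, and then (7.1). By (3.3), this gives the theorem with
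$$C_{b'}(z)=\sum_be_b(f)(E^{-1})_{bb'} .$$
These coefficients are computed from the germs alone, so they do not depend on $y$ or $\nu$. □

# 8 Removing the cutoffs

**Lemma 8.1.** *For $\gamma<\delta$, $T\ge T_0\vee t$ and $\Psi\in\mathcal T_t$ with $|\Psi|\le1$,*
$$\Big|\frac d{dT}\mathbb E_T^\rho\Psi\Big|\lesssim_t|\mathrm{supp}\,\rho|\,T^{-1-\gamma},\qquad|\mathbb E_T^\rho\Psi-\mathbb E_T^{\rho'}\Psi|\lesssim_t\|\rho-\rho'\|_{L^1}.\tag{8.1}$$

**Proof.** Under $\mathbb P^0$, the process $T\mapsto V_T(\varphi_T)$ is a martingale. Itô's formula gives
$$\frac d{dT}\mathbb E_T^\rho\Psi=\frac{\lambda^2}2\int\mathrm{Cov}_T^\rho\big(\Psi,f(\varphi_T;y)\big)\,dy,\qquad f=\mathbf B_T(v_T^{[1]},v_T^{[1]}).$$
The functional $f$ is even and vanishes for $y\notin\mathrm{supp}\,\rho$. Its norms are $O(T^{-2\delta+\varepsilon})$. Apply Lemma 7.1 with $s=T$ and $\kappa<1-\delta$. As in Proposition 3.3, only the core $1$ has a nonzero coefficient, and constants do not affect a covariance. Each covariance is therefore $O(T^{-\kappa-2\delta+\varepsilon})$. Take $\kappa$ close to $1-\delta$.

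For the second bound, interpolate linearly from $\rho$ to $\rho'$. The derivative of the expectation is
$$-\lambda\int(\rho'-\rho)(y)\,\mathrm{Cov}\big(\Psi,{:}\cos\beta\varphi_T(y){:}_T\big)\,dy .$$
The hierarchy with seed ${:}\cos\beta\phi(y){:}_t$ is even, and its counterterms have dimension less than $1-\delta$. They are again constants. By (5.1) and (5.3), the covariance is uniformly bounded. □

**Proof of Theorem 1.5.** By (2.2), the limiting law of $\varphi_1$ determines the characteristic functional of any limit of $\nu_T^\rho$ on $e^{-A}\mathcal S$. This set is dense in $\mathcal S$, and the functionals are equicontinuous by (2.3). So tightness and (8.1) show that $\nu^\rho$ exists and is continuous in $\rho\in L^1$.

*Reflection positivity.* Let $\rho$ be symmetric in the line $x_1=0$. Suppose first that it vanishes for $|x_1|<a$. The measure $\nu_T^\rho$ is the law of $K\Phi$, where $K=e^{-A/2T}$ and $\Phi$ is the massive free field weighted by $e^{-V_T(K\Phi)}$.

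Let $K_a$ be a smooth radial truncation of the kernel of $K$ to $|x|<a$. Under the free measure, $\|(K-K_a)\Phi(x)\|_2\lesssim e^{-cT}$ for some $c=c(a)>0$, while $|V_T|\lesssim_\rho T^{1-\delta}$. Replacing $K$ by $K_a$ therefore changes the characteristic functional by $O(e^{CT^{1-\delta}-cT})$, which tends to zero.

After this replacement, the weight is the product of a function of $\Phi$ in one half-plane and its reflection. Reflection positivity of the free field then gives the required inequality for $\nu^\rho$, for test functions supported in $x_1>a$. For general symmetric $\rho$, apply this to $\rho\mathbf 1_{|x_1|\ge a}$ and let $a\to0$.

*The infinite-volume limit.* Let $\lambda\le0$. We recall the proof of the Ginibre inequality [10, 11]
$$\mathrm{Cov}_T^\rho\big(\cos\varphi_T(f),\cos\beta\varphi_T(x)\big)\ge0 .$$
Take two independent copies of the field, and pass to their sum and difference divided by $\sqrt2$. These are independent and identically distributed under the Gaussian measure. A sum of two cosines becomes twice a product of cosines, and a difference becomes minus twice a product of sines. After expanding the weight, every term is a nonnegative multiple of a square.

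It follows that $\nu^\rho(e^{i\phi(f)})=\nu^\rho(\cos\phi(f))$ is nondecreasing in $\rho$. As $\rho\to1$, it converges to its supremum over all volume cutoffs. That supremum is Euclidean invariant. Together with tightness, this gives the existence and invariance of $\nu$. Reflection positivity follows by using symmetric cutoffs, and the Gaussian bound follows from Lemma 2.1. The statement about joint limits follows by integrating the first bound in (8.1). □

# A Heat kernel estimates

The kernel of $\dot G_t$ is $(4\pi t)^{-1}e^{-m^2/t-t|x|^2/4}$. For all $\mu$ and $N$,
$$|\partial^\mu\dot G_t(x)|\lesssim\langle t\rangle^{|\mu|/2-1}w_t(x)^{-N}.\tag{A.1}$$
For $t\ge1$ this is scaling. For $t\le1$ it follows from $m^2/2t+t|x|^2/8\ge m|x|/2$. Integrating in $t$ and using $1-e^{-u}\le1\wedge u$ gives, for $t\le s$,
$$\begin{gathered}G_{t,s}(0)=\frac1{4\pi}\log\frac{\langle s\rangle}{\langle t\rangle}+O(1),\qquad|\partial^\mu G_{t,s}|\lesssim\langle s\rangle^{|\mu|/2}\mathfrak l_s,\\0\le G_{t,s}(0)-G_{t,s}(x)\lesssim1+\log w_s(x).\end{gathered}\tag{A.2}$$
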